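# The sharp symmetry threshold for the fractional Caffarelli–Kohn–Nirenberg inequality in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In all dimensions above an absolute constant, for every order $s\in(0,1)$ and every subcritical exponent, we prove that the extremals of the fractional Caffarelli–Kohn–Nirenberg inequality are radial if and only if the radial minimizer is linearly stable. The transition occurs at a single value of the Hardy parameter, whose two-term asymptotics we compute. In every dimension $n\ge3$ we give explicit ranges of symmetry and of symmetry breaking that match up to an absolute factor.

## 1. Introduction

Let $n\ge2$, $0<s<1$ and $2<q<\frac{2n}{n-2s}$. Put
$$\sigma=n\Big(\frac12-\frac1q\Big)\in(0,s),\qquad b=s-\sigma,\qquad H_s=4^s\,\frac{\Gamma(\frac{n+2s}4)^2}{\Gamma(\frac{n-2s}4)^2}.$$
For $\lambda>-H_s$ consider
$$J_\lambda(u)=\frac{\|(-\Delta)^{s/2}u\|_2^2+\lambda\||x|^{-s}u\|_2^2}{\||x|^{-b}u\|_q^2},\qquad u\in\dot H^s(\mathbb R^n)\setminus\{0\}.$$
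An *extremal* minimizes $J_\lambda$ among all functions, and a *radial minimizer* minimizes it among radial functions. Both exist [MN1].

**Known results.** For $s=1$, Felli and Schneider [FS] found the value of $\lambda$ at which the radial minimizer loses stability: $H_1+\lambda=4(n-1)/(q^2-4)$. Dolbeault, Esteban and Loss [DEL] proved that extremals are radial up to this value.

For $s<1$ the radial minimizer is not explicit and the flow method of [DEL] is not available. To my knowledge, the best results are the following.

- Extremals are radial for $\lambda\le0$ [GS, DMPS], and they are then nondegenerate [MN2, DGK].
- Musina and Nazarov [MN1, Theorem 1.1] proved that no extremal is radial if $\lambda$ is large. They left open whether the set of such $\lambda$ is connected, and had no conjecture for the threshold.
- Ao, DelaTorre and González [ADG] proved symmetry breaking for fixed $\lambda>0$ and $q$ near the critical exponent. They predicted a separating curve of Felli–Schneider type.
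- De Nitti, Glaudo and König [DGK] proved symmetry for bounded $\lambda$ and $q$ sufficiently close to $2$.

None of these results determines the symmetry range for any triple $(n,s,q)$. We determine it for all $s$ and $q$ once $n$ is large.

**Theorem 1.** *There is an absolute constant $n_0$ with the following property. For all $n\ge n_0$, $s\in(0,1)$ and $q\in(2,\frac{2n}{n-2s})$ there is $\lambda_*>0$ such that:*

*(a) If $-H_s<\lambda\le\lambda_*$, every extremal is radial.*

*(b) If $\lambda>\lambda_*$, the second variation of $J_\lambda$ at every radial minimizer has a negative direction. In particular, no extremal is radial.*

*(c) As $n\to\infty$, uniformly in $s$ and $q$,*
$$\lambda_*=\frac{s-\sigma}{\sigma}\,H_s\Big(1+\frac{(3+o(1))\,s}{n}\Big).$$

The constant $n_0$ comes from a compactness argument and is not computed. For $n<n_0$ the sharp statement remains open, but we have explicit bounds.

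**Theorem 2.** *Let $d=4^s\,\Gamma(\frac{n+2+2s}4)^2/\Gamma(\frac{n+2-2s}4)^2-H_s$.*

*(a) If $n\ge2$ and $H_s+\lambda>\frac{(q+2)d}{2q(q-2)}$, every radial minimizer is unstable. For $n\ge3$ this holds in particular if $H_s+\lambda\ge\frac{n(n-1)}{(n-2)^2}\frac{sH_s}{\sigma}$.*

*(b) If $n\ge3$ and $H_s+\lambda\le\frac18\frac{sH_s}\sigma$, every extremal is radial.*

**Method.** The main step is to show that radial and nonradial extremals cannot coexist. As $n\to\infty$ the problem tends to the Gaussian logarithmic Sobolev inequality. This limit is familiar for Sobolev inequalities; see [DEFFL]. The limit alone does not decide the question, because at the threshold it has a whole family of nonradial optimizers. We remove this degeneracy with an exact identity of Kazdan–Warner type, from which the small factor $b/n$ can be divided out.

The identity comes from differentiating along translations, a device used for $\lambda\le0$ in [MN2]. The proof of Theorem 2(b) is in the spirit of [DELT].

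## 2. Preliminaries

Put $\delta=q-2$ and $p=q-1$, so that $\delta/q=2\sigma/n$. Let
$$\ell(y)=\frac{y^\delta-1}{\delta},\qquad N(y)=y\,\ell(y).$$

### The cylinder

The substitution $v(t,\theta)=e^{(n/2-s)t}u(e^t\theta)$ turns $J_\lambda$ into $\langle v,(P_s+\lambda)v\rangle/\|v\|_q^2$ on $H^s(\mathcal C)$, where $\mathcal C=\mathbb R\times\mathbb S^{n-1}$. On spherical harmonics of degree $j$, at frequency $\xi$ in $t$, the operator $P_r$ has symbol
$$P_r(j,\xi)=4^r\,\frac{|\Gamma(\frac n4+\frac{r+j+i\xi}2)|^2}{|\Gamma(\frac n4+\frac{-r+j+i\xi}2)|^2},\qquad P_r(0,0)=H_r;$$
see [ADG, Section 2]. Define
$$\kappa=\frac{sH_s}{\sigma(H_s+\lambda)},\quad E_r=\frac n{4r}\Big(\frac{P_r}{H_r}-1\Big),\quad D=\frac{2\kappa}qE_s,\quad B=\frac{P_s+\lambda}{H_s+\lambda}=1+\delta D .$$
Note that $\kappa$ decreases as $\lambda$ increases. By the same reference,
$$\langle g,Dg\rangle=\frac12\iint k\,(g-\check g)^2,\qquad k=c\,\big(\cosh(t-\check t)-\theta\cdot\check\theta\big)^{-\frac{n+2s}2},$$
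where $c>0$ and a check denotes evaluation at the second point. Since $D(1,\xi)-D(0,\xi)$ is the cosine transform of $\int k\,(1-\theta\cdot\check\theta)\,d\check\theta\ge0$, we have
$$D(1,\xi)-D(0,\xi)\le D(1,0).\tag{2.1}$$

Because $q=2n/(n-2\sigma)$, Lieb's sharp Sobolev inequality [L] says that
$$U=(\cosh t)^{-n/q}\ \text{ minimizes }\ \langle g,P_\sigma g\rangle/\|g\|_q^2.\tag{2.2}$$

### Standard facts about minimizers

Let $S\le S^{\rm rad}$ be the infima of $\langle g,Bg\rangle/\|g\|_q^2$ over all functions and over radial functions. By a *minimizer* we mean an extremal or a radial minimizer, normalized so that
$$v>0,\qquad Bv=v^p,\quad\text{equivalently}\quad Dv=N(v).$$
Then $\|v\|_q^\delta$ equals $S$ or $S^{\rm rad}$, respectively, and $\int v^2\le\int v^q$.

For fixed $(n,s,q)$ the problem on $\mathcal C$ is subcritical. The usual bootstrap shows that minimizers are bounded, tend to $0$ as $|t|\to\infty$, and lie in $H^{1+s}$. Both infima are continuous in $\lambda$. By concentration-compactness, if $\lambda_i\to\lambda$, then extremals for $\lambda_i$ converge in $H^s$ to an extremal for $\lambda$, up to translations and a subsequence. The same holds for radial minimizers.

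Let $R$ be a reflection $t\mapsto2t_0-t$ or a reflection of the sphere. Polarization preserves $L^r$ norms, and it strictly lowers $\langle v,Dv\rangle$ unless $v-v\circ R$ has one sign on each side of the mirror. Choosing $t_0$ to bisect $\int v^q$, we may therefore assume that **minimizers are even in $t$**.

Rotate an extremal so that $\int\theta v^q$ is parallel to $e_n$. It is then invariant under all reflections of the sphere that fix $e_n$. Thus **it depends only on $(t,\theta_n)$**. If it is also even in $\theta_n$, the same argument shows that it is radial.

### The symbols

The integral formula for the digamma function gives $P_r/H_r=e^{rA_r}$, where
$$A_r=4\int_0^\infty\frac{\sinh ry}{ry}\,\frac{e^{-ny/2}}{1-e^{-2y}}\,(1-e^{-jy}\cos\xi y)\,dy,\qquad E_r=\frac n4\int_0^{A_r}e^{ra}\,da.\tag{2.3}$$
So $A_r$ and $E_r$ increase with $r$. Using $1-e^{-2y}\le2y$ we get, for $n\ge3$ and $0<r\le1$,
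$$\frac n4\log\Big(1+\frac{4j}n+\frac{4\xi^2}{n^2}\Big)\le\frac n4A_r\le E_r\le E_1=\frac{n\,\big(j(j+n-2)+\xi^2\big)}{(n-2)^2}.\tag{2.4}$$
For $j\ge1$ we have $e^{-jy}\cos\xi y\le e^{-y}\cosh y$, and hence
$$P_\sigma(j,\xi)\ge P_\sigma(1,i)=pH_\sigma .\tag{2.5}$$

## 3. Proof of Theorem 2

**(a)** With $X=\xi^2$, the product formula for $\Gamma$ gives
$$\frac{P_s(0,\xi)}{H_s}=\prod_{i\ge0}\frac{1+X/\alpha_i}{1+X/\beta_i},\qquad\alpha_i=(\tfrac n2-s+2i)^2,\quad\beta_i=(\tfrac n2+s+2i)^2.$$
Let $F(X)$ be the logarithm of this product. Let $\Omega$ be the union of the disjoint intervals $(\frac1{X+\beta_i},\frac1{X+\alpha_i})$. Then $F'=|\Omega|$ and $-F''=\int_\Omega2y\,dy\ge|\Omega|^2$. So $e^F$ is concave in $X$, and $\xi\partial_\xi D(0,\xi)\le2D(0,\xi)$.

Let $V$ be a radial minimizer. Stationarity under $V\mapsto V(at)$ gives
$$\frac\delta q\int V^q=\delta\langle V,(\xi\partial_\xi D)V\rangle\le2\Big(\int V^q-\int V^2\Big).$$
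Thus $\int V^2\le\frac{q+2}{2q}\int V^q$. By (2.1), the function $\omega=\sqrt n\,\theta_nV$ satisfies
$$\langle\omega,B\omega\rangle-p\int V^\delta\omega^2\le\frac d{H_s+\lambda}\int V^2-\delta\int V^q<0.$$
The left side is a positive multiple of the second variation in the direction $\omega$. The last assertion of (a) follows from $d\le4sH_s(n-1)/(n-2)^2$, which is a case of (2.4).

**(b)** Here $\kappa\ge8$. Symmetry is known for $\lambda\le0$, so assume $\lambda>0$. Then $\kappa\sigma<1$, so $\sigma<1/8$ and $X:=\kappa\delta<4/(n-2\sigma)<3/2$. Put $S_0=\|U\|_2^2/\|U\|_q^2$.

We have $B\ge1+\kappa(P_\sigma/H_\sigma-1)$. If $\omega$ has zero spherical means, then (2.5) and (2.2) give
$$\langle\omega,B\omega\rangle\ge\frac{1+X}{p}\,\frac{\langle\omega,P_\sigma\omega\rangle}{H_\sigma}\ge\frac{1+X}p\,S_0\|\omega\|_q^2 .$$

With $m=n/q$ we have $\|U'\|_2^2/\|U\|_2^2=\frac{m^2}{2m+1}\le\frac{n^2}{4(n+1)}$. Testing with $U(t/4)$ and using (2.4) gives
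$$S\le2^\delta\Big(1+\frac{n^3X}{64(n+1)(n-2)^2}\Big)S_0\le2^\delta\Big(1+\frac X9\Big)S_0 .$$
Moreover,
$$\log\frac{1+X}{1+X/9}\ge\frac{8X}{9(1+X)}\ge\frac{128}{45}\,\delta>\log(p^22^\delta).$$
Hence $\langle\omega,B\omega\rangle>pS\|\omega\|_q^2$ unless $\omega=0$.

Let $v$ be an extremal, $\tilde v$ a rotated copy, and $\omega=v-\tilde v$. By Hölder's inequality,
$$\langle\omega,B\omega\rangle=p\int_0^1\!\!\int\big(av+(1-a)\tilde v\big)^\delta\omega^2\,da\le pS\|\omega\|_q^2.\tag{3.1}$$
So $\omega=0$, and $v$ is radial. ∎

## 4. Inequalities attached to a minimizer

For a minimizer $v$, let $\mu_v$ be the probability measure with density $v^q/\int v^q$. For $vg\in H^s$, the ground state representation (cf. [FLS]) reads
$$\frac{\langle vg,B(vg)\rangle}{\int v^q}=\int g^2d\mu_v+\delta\,\mathcal E_v(g),\qquad\mathcal E_v(g)=\frac1{2\int v^q}\iint k\,v\check v\,(g-\check g)^2 .$$
The form $\mathcal E_v$ is a Dirichlet form on $L^2(\mu_v)$. Its generator is $\mathcal L_vg=v^{-p}(D-\ell(v))(vg)$. It has compact resolvent because $v\to0$ at infinity.

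If $v$ is an extremal, minimality says
$$\|g\|^2_{L^q(\mu_v)}\le\|g\|^2_{L^2(\mu_v)}+\delta\,\mathcal E_v(g).$$
Linearization at $g=1$ and Jensen's inequality give, respectively,
$$\operatorname{Var}_{\mu_v}(g)\le\mathcal E_v(g),\qquad\operatorname{Ent}_{\mu_v}(g^2)\le q\,\mathcal E_v(g).\tag{4.1}$$
By Gross's theorem [G; Da, Chapter 2], for $q\le3$ and $2\le r<\infty$ there is $T$, depending only on $r$, such that $e^{-T\mathcal L_v}$ is a contraction from $L^2(\mu_v)$ to $L^r(\mu_v)$. If $v$ is only a radial minimizer, these statements hold for radial $g$.

The next lemma is a variant of Herbst's argument.

**Lemma 3.** *Let $q\le12/5$ and let $v,V$ be any two extremals for the same $\lambda$. Put $f=v/V$ and $\mathsf K(v,V)=\int\log f\,d\mu_v\ge0$.*

*(a) If $\mu_v(f\le L)\ge c>0$, then $\mathsf K(v,V)\le C(L,c)$.*

*(b) For all $r>0$, $\int f^rd\mu_v\le\exp\big((1+r)^{5/2}\,\mathsf K(v,V)\big)$.*

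*Proof.* We have $d\mu_v=f^qd\mu_V$ and $\mathcal L_Vf=N(f)$. Let $g=\min(f,M)$ with $M\ge3$. For $\phi(y)=\log y$ or $\phi(y)=y^{r/2}$, put $\Psi(y)=\int_0^ya^2\phi'(a)^2da$. The Cauchy–Schwarz inequality gives
$$f\check f\,\big(\phi(g)-\phi(\check g)\big)^2\le(f-\check f)\big(\Psi(g)-\Psi(\check g)\big).$$
Also $N(f)f^{-q}\le(\log f)/f\le(\log g)/g$. Therefore
$$\mathcal E_v(\phi(g))\le\int\Psi(g)N(f)\,d\mu_V\le\int\Psi(g)\,\frac{\log g}g\,d\mu_v .$$
We may apply (4.1) to $\phi(g)$ by first truncating $g$ from below.

For $\phi=\log$ we obtain $\operatorname{Var}_{\mu_v}(\log g)\le\int\log g\,d\mu_v$. Chebyshev's inequality then bounds $\int\log g\,d\mu_v$ by $C(L,c)$. Letting $M\to\infty$ proves (a).

For $\phi=y^{r/2}$, the function $F(r)=\log\int g^rd\mu_v$ satisfies
$$rF'-F\le\frac{qr^2}{4(1+r)}F'.$$
Hence $F(r)\,r^{-1}(1+\frac{4-q}4r)^{-q/(4-q)}$ is nonincreasing. Its limit at $r=0$ is at most $\mathsf K(v,V)$. Since $4/(4-q)\le5/2$, letting $M\to\infty$ proves (b). ∎

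## 5. The high-dimensional limit

In Sections 5–7 we consider a sequence of parameters with
$$n\to\infty,\qquad s,q\ \text{arbitrary},\qquad\kappa\in[\tfrac12,8],\qquad\kappa\to\bar\kappa .$$
Then $\delta\to0$. We suppress the index and pass to subsequences freely. Constants do not depend on the index, and statements are meant for large $n$.

Put $\tau=\sqrt n\,t$, $z=\sqrt n\,\theta_n$ and $\zeta=\xi/\sqrt n$. We give $\mathcal C$ the measure $d\tau$ times the uniform probability measure on the sphere. This does not change the normalized minimizers.

Let $\gamma$ be the standard Gaussian measure. Using the increasing map that transports $\gamma$ to the law of $z$, we regard functions of $(\tau,z)$ as functions on the fixed space $(\mathbb R^2,d\tau\,d\gamma)$. The variable $z$ then converges in every $L^r(\gamma)$, $r<\infty$, to the Gaussian coordinate, which we also call $z$. The normalized zonal harmonics converge in $L^2(\gamma)$ to the normalized Hermite polynomials.

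By (2.4), the symbol of $D$ converges locally uniformly to $\bar\kappa(j+\zeta^2)$. This is the symbol of
$$\bar D=\bar\kappa\,(-\partial_\tau^2-\partial_z^2+z\partial_z).$$
Put
$$\bar V=e^{1/2-\tau^2/(4\bar\kappa)},\qquad\bar m=\int\bar V^2,\qquad d\bar\mu=\bar m^{-1}\bar V^2d\tau\,d\gamma,\qquad\mathcal M=\bar D-\log\bar V .$$
Then $\int\log\bar V\,d\bar\mu=1/4$. On functions even in $\tau$, the harmonic oscillator $\mathcal M$ has eigenvalues
$$i+\bar\kappa j,\qquad i=0,2,4,\dots,\quad j=0,1,2,\dots\tag{5.1}$$
with eigenfunctions $\bar V\,\mathrm{He}_i(\tau/\sqrt{\bar\kappa})\,\mathrm{He}_j(z)$.

**Lemma 4.** *Let $g=g(\tau,z)$ be bounded in $L^2$.*

*(a) Suppose $\langle g,Dg\rangle\le C$ and $\lim_{R\to\infty}\limsup_n\int_{|\tau|>R}g^2=0$. Then a subsequence converges strongly in $L^2$ to some $\bar g$, and $\langle\bar g,\bar D\bar g\rangle\le\liminf\langle g,Dg\rangle$.*

*(b) Suppose $(D-W)g=F$ and $F\rightharpoonup\bar F$ in $L^2$. Suppose that $W=W(\tau)\le C$, that $W\to\log\bar V+c$ locally uniformly, and that $\lim_{R\to\infty}\limsup_n\sup_{|\tau|>R}W=-\infty$. Then a subsequence converges strongly, and $(\mathcal M-c)\bar g=\bar F$.*

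*Proof.* (a) The lower bound in (2.4) equals $\frac n4\log(1+4(j+\zeta^2)/n)$, which increases with $n$. So the mass of $g$ at large $j+\zeta^2$ is uniformly small. The Kolmogorov–Riesz criterion applies to each harmonic component. Fatou's lemma gives the inequality.

(b) Testing the equation with $g$ gives the hypotheses of (a). Now test with $\phi(\tau)$ times a zonal harmonic of fixed degree, where $\phi\in C_c^\infty(\mathbb R)$. The upper bound in (2.4) allows passage to the limit. The limiting test functions span a core for $\mathcal M$. ∎

**Lemma 5.** *Minimizers satisfy $\int v^q\le C$ and $\int v^2e^{a|\tau|}\le C_a$ for every fixed $a$. Moreover $e^{|t|}\nabla v\in L^2$.*

*Proof.* A fixed test function of $\tau$ gives $S^{\rm rad}\le1+C\delta$. Hence $\|v\|_q\le C$.

Let $F(\tau)$ be bounded and $a$-Lipschitz, with $a$ in a fixed bounded interval. For $g\in H^s$,
$$\langle e^Fg,D(e^Fg)\rangle-\langle e^{2F}g,Dg\rangle=\iint k\,e^Fg\,e^{\check F}\check g\,\big(\cosh(F-\check F)-1\big)\le16a^2\|e^Fg\|_2^2.\tag{5.2}$$
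Indeed, integrating over the second point and using (2.3) at $\xi=ia\sqrt n$, we get
$$\int k\,\big(\cosh a(\tau-\check\tau)-1\big)=-D(0,ia\sqrt n)\le-\frac{\kappa n}4\log\Big(1-\frac{4na^2}{(n-2)^2}\Big)\le16a^2 .$$

Taking $g=v$ in (5.2) gives $\int v^2e^{2F}\le2\int v^qe^{2F}$, and then
$$\mathcal E_v(e^F)\le32a^2\int e^{2F}d\mu_v.$$
Let $F$ be $a$ times an odd truncation of $\tau$; it has mean zero. By (4.1), the derivative of $a^{-1}\log\int e^{2F}d\mu_v$ with respect to $a$ is at most $C$. Hence $\int e^{2a\tau}d\mu_v\le e^{Ca^2}$, which gives the weighted bound.

Finally, let $g$ be the derivative of $v$ in $t$ or along a rotation. Then $Bg=pv^\delta g$. With $F=\min(|\tau|,R)$, (5.2) gives $\int e^{2F}g^2\le2p\int v^\delta e^{2F}g^2$. For fixed $n$, $v\to0$ at infinity. Letting $R\to\infty$ shows that $e^{|\tau|}g\in L^2$. ∎

From now on $V$ denotes a radial minimizer. We write $\mu=\mu_V$, $\mathcal L=\mathcal L_V$, and $|g|_r$ for the norm of $L^r(\mu)$.

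**Lemma 6.** *We have $\|V_\tau\|_2\le C$, $V\le Ce^{-|\tau|}$, and $V\to\bar V$ uniformly.*

*Proof.* Suppose that $R=\|V_\tau\|_2\to\infty$. Then $V\le C\sqrt R\le R$. For a small fixed $c>0$, at least half of the $L^2$ mass of $V_\tau$ lies at frequencies $|\zeta|\ge cR$. Since $DV_\tau=(1+p\,\ell(V))V_\tau$, it follows that
$$\inf_{j=0,\ |\zeta|\ge cR}D\le6\,\ell(R).$$

On the other hand, $E_s\ge E_\sigma$ and (2.4) give $D\ge\kappa\,\ell\big((1+4\zeta^2/n)^{n/(2q)}\big)$. The quantity $(1+4\zeta^2/n)^n$ increases with $n$. So for $|\zeta|\ge cR$, the argument of $\ell$ eventually exceeds any fixed power $R^M$. Since $\ell(R^M)\ge M\ell(R)$, this is a contradiction.

The pointwise bound now follows from Lemma 5. A subsequence converges uniformly to an even nonnegative solution $y\in H^1(\mathbb R)$ of $-\bar\kappa y''=y\log y$. We have $\max y\ge1$ because $\int V^2\ell(V)\ge0$. The first integral $\bar\kappa y'^2=y^2(\frac12-\log y)$ shows that $\max y=e^{1/2}$. Uniqueness for the initial value problem and evenness give $y=\bar V$. ∎

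In particular $\int V^q\to\bar m$. By Hölder's inequality,
$$c\,|g|_2\le\|Vg\|_2\le\|V(1+|\ell(V)|)g\|_2\le C|g|_4.\tag{5.3}$$
We shall use (5.3) together with the fact that a sequence bounded in $L^2$ which converges almost everywhere also converges weakly.

Let $\nu$ be the lowest eigenvalue of $\mathcal L$ on functions odd in $\theta_n$. For two points of $\{\theta_n>0\}$, reflecting one of them strictly decreases $k$. By the Perron–Frobenius argument, $\nu$ is simple and has an eigenfunction $\Phi$ with $z\Phi\ge0$ and $|\Phi|_2=1$.

The operator $\mathcal L$ commutes with $\tau\mapsto-\tau$ and with the projection on harmonics of degree one. So $\Phi=z\,h(\tau)$ with $h\ge0$ even. The function $\varphi=V\Phi$ satisfies
$$D\varphi=(\ell(V)+\nu V^\delta)\varphi,\qquad(B-pV^\delta)\varphi=\delta(\nu-1)V^\delta\varphi.\tag{5.4}$$
Thus $V$ is unstable if $\nu<1$.

**Lemma 7.** *We have $\nu\to\bar\kappa$, $\varphi\to z\bar V$ in $L^2$, and $|\Phi|_r\le C_r$ for all $r<\infty$.*

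*Proof.* By (2.1), $\nu\le\mathcal E_V(z)\le D(1,0)\le C$. Also $\|\varphi\|_2^2\le\langle\varphi,B\varphi\rangle\le C$. By Lemma 4(b), $\varphi$ converges strongly to an eigenfunction of $\mathcal M$ of squared norm $\bar m$. This limit is $z$ times a nonnegative function of $\tau$. So it equals $z\bar V$, and $\nu\to\bar\kappa$.

Every component of $\theta h$ is an eigenfunction with eigenvalue $\nu$. Positivity of the semigroup therefore gives the pointwise bound
$$e^{-T\nu}h=|e^{-T\mathcal L}(\theta h)|\le e^{-T\mathcal L}h .$$
Hypercontractivity on radial functions bounds $|h|_r$. The moments of $z$ are bounded. ∎

**Proposition 8.** *For all large $n$ and all $s,q$, the even radial minimizer is unique for $\kappa\in[\frac12,8]$, and $\nu$ is a continuous, strictly increasing function of $\kappa$ on this interval.*

*Proof.* Suppose that uniqueness or strict monotonicity fails along a sequence. Then there are radial minimizers $V\ne\tilde V$ with parameters $\kappa$ and $\tilde\kappa=(1+\eta)\kappa$, where either $\eta=0$, or $\eta>0$ and $\tilde\nu\le\nu$. By Lemma 7, $\eta\to0$.

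The difference $Y=\tilde V-V$ solves
$$(D-W)Y=-\frac\eta{1+\eta}N(\tilde V),\qquad W=\int_0^1N'(V+aY)\,da .$$
Lemma 4(b) applies with $c=1$. By (5.1), $\mathcal M-1$ is invertible on even functions of $\tau$. Applying the lemma to $Y/\|Y\|_2$ shows that $\|Y\|_2\le C\eta$. In particular $\eta>0$. Applying it to $Y/\eta$ gives
$$Y/\eta\to-(\mathcal M-1)^{-1}(\bar V\log\bar V)=\frac{\tau^2}{4\bar\kappa}\bar V\quad\text{in }L^2.$$

Pairing the equations (5.4) for $\varphi$ and $\tilde\varphi$ yields
$$\frac{\tilde\nu-\nu}\eta\int\tilde V^\delta\varphi\tilde\varphi=\int(\ell(V)+\nu V^\delta)\varphi\tilde\varphi-(1+\delta\nu)\int\frac Y\eta\,\vartheta\,\varphi\tilde\varphi,$$
where $\vartheta=\int_0^1\ell'(V+aY)\,da\le C(V\tilde V)^{-1/2}$. By (5.3) and Lemma 7,
$$\|\vartheta\varphi\tilde\varphi\|_2^2\le C\|V\Phi^2\|_2\|\tilde V\tilde\Phi^2\|_2\le C,$$
so $\vartheta\varphi\tilde\varphi\rightharpoonup z^2\bar V$. The right side of the identity therefore tends to $\bar m(\frac14+\bar\kappa)-\frac14\bar m>0$. Hence $\tilde\nu>\nu$, a contradiction.

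For fixed $(n,s,q)$, uniqueness and compactness show that $V$ depends continuously on $\kappa$ in $L^q$, up to translations. Continuity of $\nu$ follows from the formula
$$1+\delta\nu=\inf_{\omega\text{ odd in }\theta_n}\frac{\langle\omega,B\omega\rangle}{\int V^\delta\omega^2}.\tag{5.5}$$
∎

## 6. Two identities of Kazdan–Warner type

Define
$$\chi=\frac{n(1-\kappa)}{2qb},\qquad G(y)=y^2(\ell(y)-\chi),\qquad\psi=ze^{-t}.$$
The number $\chi$ need not be bounded along the sequence. It is chosen so that
$$\frac{s\lambda}{H_s+\lambda}=s-\sigma\kappa=b\,(1+\delta\chi).\tag{6.1}$$
By Lemma 6, $\psi$ is bounded in every $L^r(\mu)$ with $r<\infty$, and in $L^2$ we have
$$\psi V\to z\bar V,\qquad\psi V^p\to z\bar V,\qquad\psi V\ell(V)\to z\bar V\log\bar V.\tag{6.2}$$

**Lemma 9.** *(a) Every minimizer satisfies $\int\psi\,G(v)=0$.*

*(b) The number $I=\int\psi\,G'(V)\varphi$ has the same sign as $\nu-1$, and*
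$$I=2\bar m\Big(\frac34-\chi\Big)+o(1+|\chi|).$$
*In particular, $\nu\ge1$ implies $\limsup\chi\le\frac34$, and $\nu=1$ implies $\chi\to\frac34$.*

*Proof.* The function $u$ on $\mathbb R^n$ corresponding to $v$ solves
$$(-\Delta)^su=F:=(H_s+\lambda)|x|^{-bq}u^p-\lambda|x|^{-2s}u .$$
By Lemma 5, $|x|^{s-1}F$ and $|x|^s\nabla F$ belong to $L^2$. The dual Hardy inequality gives $\partial_nF\in\dot H^{-s}$, so $\partial_nu\in\dot H^s$. Translation invariance of the $\dot H^s$ norm gives $\int F\,\partial_nu=0$. Integrating by parts, we obtain
$$b\,(H_s+\lambda)\int\psi v^q=s\lambda\int\psi v^2 .$$
By (6.1), this is (a).

Now take $v=V$ and differentiate the equation in $x_n$. On the cylinder this reads
$$(B-pV^\delta)Z=b\,\delta\,\psi\,G'(V),\qquad Z=\psi\big((\tfrac n2-s)V-\sqrt n\,V_\tau\big).$$
Pairing with $\varphi$ and using (5.4), we get
$$bI=(\nu-1)\int V^\delta\varphi Z.$$
By Lemmas 6 and 7, $n^{-1}\int V^\delta\varphi Z\to\bar m/2>0$. This proves the statement about the sign. The expansion of $I$ follows from $G'(V)=V^p+2V(\ell(V)-\chi)$ and (6.2). ∎

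## 7. Radial and nonradial extremals do not coexist

**Proposition 10.** *For all large $n$, all $s,q$ and all $\kappa\in[\frac12,8]$, if $S=S^{\rm rad}$ then every extremal is radial.*

*Proof.* Suppose that along a sequence there are a radial extremal $V$ and a nonradial extremal $v$. Put $f=v/V$. Since $V$ is an extremal, $\nu\ge1$. Lemmas 7 and 9 give
$$\bar\kappa\ge1,\qquad I\ge0,\qquad\limsup\chi\le\tfrac34.\tag{7.1}$$

**Step 1: $\langle v,Dv\rangle\le C$.** Put $\beta=b/n$ and $\rho=\kappa-1+6\beta$. By (7.1), $1-\kappa\le5\beta$. Hence $\rho\ge\beta$ and $|\kappa-1|\le7\rho$.

Multiply $U$ by a constant so that $\|U\|_q=\|v\|_q$. As a function of $\tau$, $U$ is then bounded in $H^3(\mathbb R)$. We have
$$B=1+\tfrac{4\sigma}n\kappa E_s,\qquad P_\sigma/H_\sigma=1+\tfrac{4\sigma}nE_\sigma.$$
At fixed $L^q$ norm, $v$ minimizes the first quadratic form and $U$ minimizes the second. Subtracting, we find
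$$\langle v,(\kappa E_s-E_\sigma)v\rangle\le\langle U,(\kappa E_s-E_\sigma)U\rangle.\tag{7.2}$$

For $j=0$, (2.3) gives $A_1\le C\zeta^2/n$ and
$$\partial_rA_r\le C\xi^2\int_0^\infty\frac{y^3e^{y-ny/2}}{1-e^{-2y}}\,dy\le\frac{C\zeta^2}{n^2}.$$
Hence
$$\partial_rE_r\le\frac n4e^{A_1}(\partial_rA_r+A_1^2)\le\frac Cn(1+\zeta^2)^3.$$
Integrating over $r\in[\sigma,s]$, we see that the right side of (7.2) is at most $C(|\kappa-1|+\beta)\le C\rho$.

For all $(j,\zeta)$, Jensen's inequality in (2.3) gives $E_s\ge e^{bA_\sigma/2}E_\sigma$. If $j+\zeta^2\ge4$, then $bA_\sigma/2\ge7\beta$ by (2.4), so $E_\sigma\le(1-6\beta)E_s$. If $j+\zeta^2<4$, then $E_\sigma\le E_s\le C$. In both cases
$$\kappa E_s-E_\sigma\ge\rho\,(E_s-C).$$
Dividing (7.2) by $\rho$ proves the claim.

**Step 2: the limit of $f$.** By Step 1 and Lemmas 4 and 5, $v\to\bar v$ in $L^2$ and almost everywhere. Since $\int v^2=\int V^q-\delta\langle v,Dv\rangle$, we have $\int\bar v^2=\bar m$. By Fatou's lemma, $\mu_v(f\le L)\ge c>0$ for some fixed $L$ and $c$. Lemma 3 now gives $|f|_r\le C_r$ for all $r<\infty$.

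We have the identity
$$v^2\ell(v)=V^qf^2\ell(f)+V^2\ell(V)f^2.\tag{7.3}$$
Together with (5.3) and (6.2), it lets us pass to the limit in $\int v^2\ell(v)$, $\int\psi v^2\ell(v)$ and $\int\psi v^2$. In particular $\langle\bar v,\bar D\bar v\rangle\le\int\bar v^2\log\bar v$. For $\bar f=\bar v/\bar V$ this means
$$\bar\kappa\int(\bar f_\tau^2+\bar f_z^2)\,d\bar\mu\le\int\bar f^2\log\bar f\,d\bar\mu,\qquad\int\bar f^2d\bar\mu=1.$$

The Gaussian logarithmic Sobolev inequality [G] states that
$$\int\bar f^2\log\bar f\,d\bar\mu\le\int(\bar\kappa\bar f_\tau^2+\bar f_z^2)\,d\bar\mu .$$
By Carlen's theorem [C], equality holds only for exponentials of affine functions. Since $\bar\kappa\ge1$, equality holds here. As $\bar f$ is even in $\tau$, we conclude that
$$\bar f=e^{az-a^2}\quad\text{for some }a\in\mathbb R .$$

Under $\bar f^2d\bar\mu$, the variable $z$ is Gaussian with mean $2a$ and variance $1$. Therefore
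$$\int\psi v^2\to2a\bar m,\qquad\int\psi v^2\ell(v)\to2a\bar m\Big(\frac34+a^2\Big).$$
If $a\ne0$, Lemma 9(a) gives $\chi\to\frac34+a^2$, contrary to (7.1). So $f\to1$ almost everywhere.

**Step 3: the size of $y=f-1$.** Lemma 3, with the roles of $v$ and $V$ exchanged, gives $|1/f|_r\le C_r$. Hence
$$\varepsilon^2:=\mathsf K(v,V)+\mathsf K(V,v)=\int(f^q-1)\log f\,d\mu$$
tends to $0$. Moreover $0<\varepsilon\le C|y|_4$, because the integrand is at most $Cy^2(f^2+f^{-1})$.

Apply Lemma 3(b) in both directions with $r=\varepsilon^{-4/5}$. This gives $\int\exp(\varepsilon^{-4/5}|\log f|)\,d\mu\le C$, and so
$$|y|_r\le C_r\,\varepsilon^{4/5}\qquad(r<\infty).\tag{7.4}$$

Write $y=\alpha\Phi+w$ with $w\perp\Phi$ in $L^2(\mu)$. Let $\Pi$ be the orthogonal projection on $\Phi^\perp$. By Lemma 7, it is uniformly bounded on $L^r(\mu)$ for $2\le r<\infty$. The equation $\mathcal Lf=N(f)$ becomes
$$(\mathcal L-1)w=\Pi\mathcal R,\qquad\alpha(\nu-1)=\int\mathcal R\,\Phi\,d\mu,\tag{7.5}$$
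where $\mathcal R=N(1+y)-y$. Uniformly for $y>-1$,
$$|\mathcal R|\le Cy^2,\qquad\mathcal R=\frac p2y^2+\frac{p(p-2)}6y^3+O(y^4).$$

We claim that for $g=g(\tau,z)$ even in $\tau$ and orthogonal to $\Phi$,
$$|g|_r\le C_r\,|(\mathcal L-1)g|_r\qquad(2\le r<\infty).\tag{7.6}$$
Put $F=(\mathcal L-1)g$, so that $(D-\ell(V)-V^\delta)(Vg)=V^pF$. By (5.1) and $\bar\kappa\ge1$, the operator $\mathcal M-1$ has no kernel element that is even in $\tau$ and orthogonal to $z\bar V$. Lemma 4(b) then gives $\|Vg\|_2\le C|F|_2$, by contradiction. This proves the case $r=2$. The general case follows from hypercontractivity and the formula
$$g=e^{T}e^{-T\mathcal L}g+\int_0^Te^{a}e^{-a\mathcal L}F\,da .$$

By (7.4)–(7.6), $|w|_r\le C_r\varepsilon^{8/5}$. Thus $\varepsilon\le C|y|_4\le C(|\alpha|+\varepsilon^{8/5})$, and so $\varepsilon\le C|\alpha|$. Using (7.6) once more, we get
$$0\ne\alpha\to0,\qquad|y|_r\le C_r|\alpha|,\qquad|w|_r\le C_r\alpha^2 .$$
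The second equation in (7.5) now gives $\nu\to1$. Hence $\bar\kappa=1$.

**Step 4: expansion to third order.** Subscripts $e$ and $o$ denote even and odd parts in $z$. With errors measured in any $L^r(\mu)$, $r<\infty$,
$$\mathcal R_e=\frac p2\alpha^2\Phi^2+O(\alpha^3),\qquad\mathcal R_o=p\,\alpha\Phi w_e+\frac{p(p-2)}6\alpha^3\Phi^3+O(\alpha^4).$$
By (7.6), $w_o=O(\alpha^3)$. Lemma 4(b) gives $Vw_e/\alpha^2\to\bar Vw_2$ and $Vw_o/\alpha^3\to\bar Vw_3$ in $L^2$. Here $w_3\perp z$ in $L^2(\bar\mu)$, and
$$(\mathcal M-1)(\bar Vw_2)=\tfrac12z^2\bar V,\qquad(\mathcal M-1)(\bar Vw_3)=\bar V\,\bar\Pi\big(zw_2-\tfrac16z^3\big),$$
where $\bar\Pi$ is the projection orthogonal to $z$. By (5.1), the solutions are
$$w_2=\tfrac12z^2-1,\qquad w_3=\tfrac16(z^3-3z).$$

By (7.3), $G(v)=V^qf^2\ell(f)+V^2(\ell(V)-\chi)f^2$. Only odd parts contribute to $\int\psi G(v)$, and
$$\big(f^2\ell(f)\big)_o=\alpha\Phi+w_o+(q+1)\alpha\Phi w_e+\tfrac{qp}6\alpha^3\Phi^3+O(\alpha^4),$$
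$$(f^2)_o=2\alpha\Phi+2w_o+2\alpha\Phi w_e+O(\alpha^4).$$
The first terms on the right contribute exactly $\alpha I$. For the remaining terms we use (6.2) and
$$\int z\big(w_3+3zw_2+\tfrac13z^3\big)\,d\gamma=\tfrac52,\qquad\int z\,(2w_3+2zw_2)\,d\gamma=1.$$
Lemma 9(a), divided by $\alpha^3$, becomes
$$0=\frac I{\alpha^2}+\bar m\Big(\frac52+\frac14-\chi\Big)+o(1+|\chi|).$$
By (7.1), $I\ge0$ and $\frac{11}4-\chi\ge\frac12(1+|\chi|)$ for large $n$. So the right side is positive, a contradiction. ∎

## 8. Proof of Theorem 1

Choose $n_0$ so that, for $n\ge n_0$ and all $s,q$:

- Propositions 8 and 10 hold;
- $\nu(\frac12)<1<\nu(8)$, which is possible by Lemma 7;
- $\frac{n(n-1)}{(n-2)^2}\le2$.

Fix such a triple $(n,s,q)$. Let $\kappa_*\in(\frac12,8)$ be the unique solution of $\nu(\kappa)=1$, and let $\lambda_*$ be the corresponding value of $\lambda$.

**Proof of (b).** If $\lambda>\lambda_*$, then $\kappa<\kappa_*$. For $\kappa\ge\frac12$ we have $\nu<1$, so the radial minimizer is unstable. For $\kappa<\frac12$, instability follows from Theorem 2(a).

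**Proof of (a).** Suppose that a nonradial extremal exists for some $\kappa\ge\kappa_*$. Let $\kappa_0$ be the supremum of such $\kappa$. By Theorem 2(b), $\kappa_0\le8$.

We have $S=S^{\rm rad}$ for $\kappa>\kappa_0$, and by continuity also at $\kappa_0$. By Proposition 10, every extremal at $\kappa_0$ is radial. So the supremum is not attained. Therefore $\kappa_0>\kappa_*$ and $\nu(\kappa_0)>1$.

Take nonradial extremals $v_i$ with $\kappa_i\uparrow\kappa_0$. After translations, a subsequence converges in $H^s$ to the radial extremal $V$ at $\kappa_0$. Let $\tilde v_i$ be the reflection of $v_i$ in $\theta_n$. Then $\omega_i=v_i-\tilde v_i$ is odd and nonzero. With $B$ taken at $\kappa_0$, the identity in (3.1) and formula (5.5) give
$$(1+o(1))\langle\omega_i,B\omega_i\rangle=p\int V^\delta\omega_i^2+o(1)\|\omega_i\|_q^2\le\Big(\frac{1+\delta}{1+\delta\nu(\kappa_0)}+o(1)\Big)\langle\omega_i,B\omega_i\rangle .$$
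This contradicts $\nu(\kappa_0)>1$.

**Proof of (c).** Along any sequence with $n\to\infty$ and $\kappa=\kappa_*$, Lemma 9(b) gives $\chi\to\frac34$. By (6.1),
$$\frac{\lambda_*}{H_s}=\frac b\sigma\cdot\frac{1+\delta\chi}{\kappa_*}=\frac b\sigma\cdot\frac{1+2q\chi\sigma/n}{1-2q\chi b/n}=\frac b\sigma\Big(1+\frac{(3+o(1))\,s}n\Big).$$
Since the sequence is arbitrary, the expansion is uniform in $s$ and $q$. After enlarging $n_0$, it also shows that $\lambda_*>0$. ∎

## References

[ADG] W. Ao, A. DelaTorre, M. d. M. González, Symmetry and symmetry breaking for the fractional Caffarelli–Kohn–Nirenberg inequality, *J. Funct. Anal.* 282 (2022); arXiv:2010.06004.

[C] E. Carlen, Superadditivity of Fisher's information and logarithmic Sobolev inequalities, *J. Funct. Anal.* 101 (1991).

[Da] E. B. Davies, *Heat Kernels and Spectral Theory*, Cambridge University Press, 1989.

[DGK] N. De Nitti, F. Glaudo, T. König, Non-degeneracy, stability and symmetry for the fractional Caffarelli–Kohn–Nirenberg inequality, arXiv:2403.02303.

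[DMPS] S. Dipierro, L. Montoro, I. Peral, B. Sciunzi, Qualitative properties of positive solutions to nonlocal critical problems involving the Hardy–Leray potential, *Calc. Var. Partial Differential Equations* 55 (2016).

[DEFFL] J. Dolbeault, M. J. Esteban, A. Figalli, R. L. Frank, M. Loss, Sharp stability for Sobolev and log-Sobolev inequalities, with optimal dimensional dependence, *Camb. J. Math.* 13 (2025).

[DEL] J. Dolbeault, M. J. Esteban, M. Loss, Rigidity versus symmetry breaking via nonlinear flows on cylinders and Euclidean spaces, *Invent. Math.* 206 (2016).

[DELT] J. Dolbeault, M. J. Esteban, M. Loss, G. Tarantello, On the symmetry of extremals for the Caffarelli–Kohn–Nirenberg inequalities, *Adv. Nonlinear Stud.* 9 (2009).

[FS] V. Felli, M. Schneider, Perturbation results of critical elliptic equations of Caffarelli–Kohn–Nirenberg type, *J. Differential Equations* 191 (2003).

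[FLS] R. L. Frank, E. H. Lieb, R. Seiringer, Hardy–Lieb–Thirring inequalities for fractional Schrödinger operators, *J. Amer. Math. Soc.* 21 (2008).

[GS] N. Ghoussoub, S. Shakerian, Borderline variational problems involving fractional Laplacians and critical singularities, *Adv. Nonlinear Stud.* 15 (2015).

[G] L. Gross, Logarithmic Sobolev inequalities, *Amer. J. Math.* 97 (1975).

[L] E. H. Lieb, Sharp constants in the Hardy–Littlewood–Sobolev and related inequalities, *Ann. of Math.* 118 (1983).

[MN1] R. Musina, A. I. Nazarov, A tool for symmetry breaking and multiplicity in some nonlocal problems, *Math. Methods Appl. Sci.* (2020), doi:10.1002/mma.6220.

[MN2] R. Musina, A. I. Nazarov, Complete classification and nondegeneracy of minimizers for the fractional Hardy–Sobolev inequality, and applications, *J. Differential Equations* 280 (2021).
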